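\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{condition}{Condition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\spt}{spt}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bm}{\mathbf m}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\bff}{\mathbf f}
\newcommand{\btau}{\boldsymbol\tau}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\St}{\mathbb S}
\newcommand{\Id}{\mathbb I}
\newcommand{\sR}{\mathsf R}
\newcommand{\sM}{\mathsf M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}

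\title{Three-Dimensional Isothermal Navier--Stokes Equations\\ and Re-entrant Edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the 3D compressible Navier--Stokes equations with constant viscosities and the no-slip condition in a periodic pipe of polygonal cross-section. The gas is isothermal or nearly so. If the polygon is not convex, then every smooth localized disturbance of a laminar flow, whatever its size, generates renormalized weak solutions on any prescribed time interval, provided the pipe is long enough. These solutions satisfy the energy inequality from the initial time. We also prove that the laminar flow itself is unique among finite energy weak solutions if and only if the polygon is convex.
\end{abstract}

AMS: 35Q30, 76N10, 35A02

\section{Introduction}
\subsection{Problem formulation}

Let $D\subset\mathbb R^2$ be a bounded simply connected Lipschitz polygon. We consider a viscous gas in the periodic pipe $\Omega=D\times(\mathbb R/L\mathbb Z)$ and write $x=(y,x_3)$, $y\in D$. In $Q_T=\Omega\times(0,T)$ its density $\varrho$ and velocity $\bu$ obey
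\begin{subequations}\label{ns}
\begin{gather}
\partial_t(\varrho\bu)+\dv(\varrho\bu\otimes\bu)+\nabla p(\varrho)=\dv\St(\bu)+\varrho\bff,\label{ns1}\\
\partial_t\varrho+\dv(\varrho\bu)=0,\label{ns2}\\
\bu=0\ \text{ on }\partial\Omega\times(0,T),\qquad
(\varrho,\varrho\bu)|_{t=0}=(\varrho_0,\varrho_0\bu_0),\\
p(\varrho)=\varrho^\gamma,\qquad
\St(\bu)=\nu_1(\nabla\bu+\nabla\bu^\top)+\nu_2\dv\bu\,\Id ,
\end{gather}
\end{subequations}
where $\nu_1>0$ and $\nu_1+\nu_2\ge0$. The isothermal gas corresponds to $\gamma=1$.

In three dimensions, finite energy weak solutions with large data were constructed by Lions \cite{Lions} for $\gamma\ge9/5$ and by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} for $\gamma>3/2$. Recent preprints reach $\gamma>4/3$ on the torus \cite{HPZ} and $\gamma>9/8$ in the whole space \cite{LZ}. In two dimensions Plotnikov and Weigant \cite{PW} treated $\gamma=1$ by estimating the Radon transform of the density, and Yu \cite{Yu} obtained renormalized solutions for all finite energy data. All these proofs exclude concentration of the kinetic energy, and no such estimate is available in 3D for $\gamma\le9/8$. In that range the global results in the literature require small or symmetric data, see \cite{Hoff92,Hoff95,JZ}.

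As for uniqueness, a sufficiently regular solution is unique in the energy class \cite{FJN}. Do and Khai \cite{DK} found special data with singular density for which uniqueness fails, locally in time for $\gamma>1$ and globally for $\gamma>9/8$. Their proof uses an unstable self-similar profile. Convex integration has been applied with fractional viscosity \cite{LQZZ}, and with the classical viscosity to produce solutions that leave the state of rest \cite{Rest}. The latter necessarily violate the energy inequality.

In this paper we allow the kinetic energy to concentrate, and use the concentrations to build solutions in the energy class. We work under the following hypotheses.

\begin{condition}\label{cond}
\begin{itemize}
\item The exponent satisfies $1\le\gamma\le1+1/4000$, and $\bff=(0,0,f)$ is constant.
\item The field $\bU=(0,0,W(y,t))$ is one of two laminar flows. Either $f>0$ and $W=W_0$ is the Poiseuille profile, $-\nu_1\Delta W_0=f$, $W_0\in W^{1,2}_0(D)$. Or $f=0$ and $W=e^{-\nu_1\lambda_1t}W_0$, where $W_0>0$ is a Dirichlet eigenfunction of $-\Delta$ in $D$, of any amplitude, for the first eigenvalue $\lambda_1$.
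\item The data satisfy $\varrho_0>0$ and $\varrho_0-1,\ \bu_0-\bU(0)\in C_0^\infty(D\times\mathbb R)$. For large $L$ we regard them as functions on $\Omega$.
\end{itemize}
\end{condition}

In both cases $\partial_tW=\nu_1\Delta W+f$, so $(1,\bU)$ solves \eqref{ns1}, \eqref{ns2}. Put $P(\varrho)=\varrho\log\varrho-\varrho+1$ if $\gamma=1$ and $P(\varrho)=(\varrho^\gamma-1-\gamma(\varrho-1))/(\gamma-1)$ otherwise. The energy, and the loss of energy that viscosity does not account for, are
\begin{equation}\label{loss}
\begin{split}
\cE(t)&=\int_\Omega\Big(\tfrac12\varrho|\bu|^2+P(\varrho)\Big)dx,\\
\cL(t)&=\cE_0-\cE(t)+\int_0^t\!\!\int_\Omega\big(\varrho\bff\cdot\bu-\St(\bu):\nabla\bu\big)\,dxds .
\end{split}
\end{equation}
Here $\cE_0$ is the energy of the data.

\begin{definition}\label{defsol}
A pair $\varrho\ge0$, $\bu\in L^2(0,T;W^{1,2}_0(\Omega))$ with $\cE\in L^\infty(0,T)$ is a finite energy weak solution of \eqref{ns} if it has the following properties.
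\begin{itemize}
\item For every $\bxi\in C_0^\infty(\Omega\times[0,T))$,
\begin{multline}\label{weak1}
\int_{Q_T}\Big(\varrho\bu\cdot\partial_t\bxi+\big(\varrho\bu\otimes\bu+p\,\Id-\St(\bu)\big):\nabla\bxi+\varrho\bff\cdot\bxi\Big)dxdt\\
+\int_\Omega\varrho_0\bu_0\cdot\bxi(x,0)\,dx=0 .
\end{multline}
\item For every $\psi\in C_0^\infty(\overline\Omega\times[0,T))$,
\begin{multline}\label{weak2}
\int_{Q_T}\Big(b(\varrho)(\partial_t\psi+\bu\cdot\nabla\psi)+\big(b(\varrho)-\varrho b'(\varrho)\big)\psi\dv\bu\Big)dxdt\\
+\int_\Omega b(\varrho_0)\psi(x,0)\,dx=0 ,
\end{multline}
both for $b(\varrho)=\varrho$ and for all $b\in C^1[0,\infty)$ with $b'$ compactly supported.
\item $\cL$ coincides a.e.\ with a nonnegative nondecreasing function.
\end{itemize}
\end{definition}

The last requirement combines the differential energy inequality of \cite{FNP} with the inequality from time zero of \cite{Lions}. Our first result concerns existence.

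\begin{theorem}\label{thm1}
Let Condition \ref{cond} hold, let $D$ be non-convex, and let $T>0$. There are $L_0,c_0,n_*>0$, depending on $T$ and on the data, with the following property. For every $L\ge L_0$ and every $\vartheta\in[0,c_0]$, problem \eqref{ns} has a finite energy weak solution such that
\begin{equation}\label{concl}
\varrho\in C([0,T];L^{4/3}(\Omega)),\qquad
\operatorname*{ess\,inf}_{Q_T}\varrho>0,\qquad
\cL(t)=\vartheta t^{n_*}\ \text{ a.e.}
\end{equation}
In particular, for $\vartheta=0$ the energy equality holds.
\end{theorem}

No smallness or symmetry is required of the disturbance, and the laminar flow may be arbitrarily slow. The second result shows that the geometry alone decides whether the laminar flow is unique.

\begin{theorem}\label{thm2}
Let Condition \ref{cond} hold with $(\varrho_0,\bu_0)=(1,\bU(0))$, and let $L,T>0$ be arbitrary. If $D$ is convex, then $(1,\bU)$ is the only finite energy weak solution of \eqref{ns}. If $D$ is not convex, then there are $c_0,n_*>0$ such that for every $\vartheta\in[0,c_0]$ some finite energy weak solution satisfies \eqref{concl}.
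\end{theorem}

Thus in an L-shaped pipe uniqueness fails, at every Reynolds number, for a solution with constant density and bounded H\"older continuous velocity.

\begin{remark}
Theorem \ref{thm1} does not settle the existence problem for arbitrary data in a given smooth domain. It needs a re-entrant edge and a long pipe, because the energy that controls the disturbance is drawn from the laminar flow along the whole edge. We make no claim about a local energy inequality. The upper bound on $\gamma$ has not been optimized.
\end{remark}

The proof follows the subsolution method of De Lellis and Sz\'ekelyhidi \cite{DLS} and has two parts. First we construct a flow with a positive Reynolds stress that starts from zero and feeds on the unbounded shear at the edge. For the Euler equations, subsolutions generated by a vortex sheet or by a boundary appear in \cite{Sz,BSW}. Then we replace the Reynolds stress by the momentum flux of small dense blobs of gas. A blob of mass $\Lambda^{-2}$, speed $\Lambda$ and radius $a$ has kinetic energy of order one, but dissipates only about $\Lambda^2a$ per unit time. Concentrated building blocks and temporal correctors come from \cite{BV,CL}, travelling concentrated densities from \cite{MS}, and the averaging of one block along its trajectory from \cite{BCK}. The additional difficulty here is the pressure inside a blob. We balance it by a positive divergence-free tensor, an object studied in \cite{Serre}.

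Sections \ref{prelim} and \ref{relaxed} contain auxiliary facts and the notion of a subsolution. The subsolution at the edge is built in Section \ref{edge}, and the disturbance is inserted in Section \ref{large}. Section \ref{blobs} turns subsolutions into solutions. Theorems \ref{thm1} and \ref{thm2} are deduced in Section \ref{final}.

\section{Preliminaries}\label{prelim}
\subsection{Elliptic problems in an angle}

A non-convex polygon has a vertex with interior angle $\alpha\in(\pi,2\pi)$. We place it at the origin and use polar coordinates $(r,\theta)$ in which $D$ coincides near $0$ with $K=\{0<\theta<\alpha\}$. Set $\lambda=\pi/\alpha\in(1/2,1)$. For plane fields $\St$ denotes the corresponding $2\times2$ matrix.

\begin{lemma}\label{lame}
There are $\kappa\in(2\lambda-1,\lambda)$ and $\bV\in C^\infty(\overline K\setminus\{0\};\mathbb R^2)$, vanishing on the sides of $K$, such that for all $h>0$ and $j\ge0$ the field $\bV_h(y)=\bV(y/h)$ satisfies
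\begin{equation}\label{lame1}
\dv\St(\bV_h)=\nabla\omega_h,\quad |\nabla^j\bV_h|\le c_jr^{1-j}\omega_h,\quad
\omega_h:=\frac1{r\big((r/h)^\kappa+(h/r)^\kappa\big)} .
\end{equation}
\end{lemma}

\begin{lemma}\label{corner}
There is $c_W>0$ such that $h^{-\lambda}W_0(hy)\to c_Wr^\lambda\sin\lambda\theta$ as $h\to0$, locally uniformly in $K$.
\end{lemma}

Both lemmas are proved in Appendix \ref{app}. We will use the elementary bounds
\begin{equation}\label{omega}
\omega_h\le\min\{r^{-1},\,h^\kappa r^{-1-\kappa},\,h^{-\kappa}r^{\kappa-1}\},\qquad
\omega_{h'}\le(h/h')^\kappa\omega_h\ \text{ for }h'\le h .
\end{equation}

\subsection{Symmetric tensors. Quasiperiodic trajectories}

In the plane, $\cof\nabla^2\Psi$ is symmetric and divergence-free for every $\Psi$. In a simply connected domain every symmetric divergence-free tensor has this form, and its Airy function $\Psi$ is unique up to an affine term.

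For a constant vector $\mathbf b\in\mathbb R^3$ and a symmetric tensor field $\mathsf Y$, put
\[
\mathsf B(\mathbf b,\mathsf Y)_{ij}=b_i\partial_k\mathsf Y_{jk}+b_j\partial_k\mathsf Y_{ik}-b_k\partial_k\mathsf Y_{ij}.
\]
This tensor is symmetric. The divergences of its last two terms cancel, so
\begin{equation}\label{B}
\dv\mathsf B(\mathbf b,\mathsf Y)=\mathbf b\,\dv\dv\mathsf Y .
\end{equation}

Let $\langle\cdot\rangle$ be the mean value over $\mathbb T^{10}=\mathbb R^{10}/\mathbb Z^{10}$. Call $\beta\in\mathbb R^{10}$ Diophantine if $|\beta\cdot k|\ge c|k|^{-10}$ for all $k\in\mathbb Z^{10}\setminus\{0\}$. Almost every vector has this property. Write $\partial_\beta=\beta\cdot\nabla$. Expansion in Fourier series shows that, for smooth $O$ on $\mathbb T^{10}$,
\begin{equation}\label{divisor}
\partial_\beta^2\widehat O=O-\langle O\rangle,\quad \langle\widehat O\rangle=0
\quad\text{has a smooth solution with}\quad
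\|\widehat O\|_{C^1}\le c\|O\|_{C^{32}} .
\end{equation}

\begin{lemma}\label{curve}
Let $\sM\ge0$ be a continuous symmetric matrix field with compact support in $\Omega$ and $\mu_0:=\int_\Omega\tr\sM\,dx>0$. There is a compact set $\mathcal K\subset\Omega$ containing $\spt\sM$ with the following property. For every $\varepsilon_1>0$ there are a smooth map $\Phi:\mathbb T^{10}\to\mathcal K$ and a Diophantine $\beta$ such that the measure $\langle\delta_\Phi\rangle$ has a bounded density and
\begin{gather}
|\partial_\beta\Phi|^2\le1+\varepsilon_1,\qquad \langle|\partial_\beta\Phi|^2\rangle\ge1-\varepsilon_1,\label{curve1}\\
\big\|\mu_0\langle\partial_\beta\Phi\otimes\partial_\beta\Phi\,\delta_\Phi\rangle-\sM\big\|_{L^\infty(\Omega)}\le\varepsilon_1 .\label{curve2}
\end{gather}
\end{lemma}

The proof is also given in Appendix \ref{app}.

\section{Relaxed problem}\label{relaxed}

We relax \eqref{ns} by allowing an additional positive stress:
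\begin{equation}\label{rel}
\begin{gathered}
\partial_t(\varrho\bu)+\dv\big(\varrho\bu\otimes\bu+p(\varrho)\Id-\St(\bu)+\sR\big)=\varrho\bff,\\
\partial_t\varrho+\dv(\varrho\bu)=0 .
\end{gathered}
\end{equation}

\begin{definition}\label{defsub}
A triple $(\varrho,\bu,\sR)$ is a subsolution with data $(\varrho_0,\bu_0)$ if
\begin{itemize}
\item it is smooth and satisfies \eqref{rel} in the open set $Q_T$, and $\sR$ is symmetric and positive definite there;
\item $\varrho$ and $1/\varrho$ are positive and bounded, $\bu\in L^2(0,T;W^{1,2}_0(\Omega))$, and $\varrho,\bu\in C([0,T];L^2(\Omega))$ take the values $\varrho_0,\bu_0$ at $t=0$;
\item $t\mapsto\sR(t)$ is bounded and continuous from $(0,T]$ to $L^1(\Omega)$.
\end{itemize}
Its energy reserve is the function $\mathcal G(t)=\cL(t)-\frac12\int_\Omega\tr\sR(x,t)\,dx$, with $\cL$ given by \eqref{loss}.
\end{definition}

\begin{lemma}\label{subweak}
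A subsolution satisfies \eqref{weak2}. It also satisfies \eqref{weak1} with the term $\int_{Q_T}\sR:\nabla\bxi$ added on the left.
\end{lemma}

\begin{proof}
For test functions with compact support in $x$ this follows from \eqref{rel} and the chain rule. For a general $\psi$ we insert a cut-off at distance $s$ from $\partial\Omega$. The resulting error in \eqref{weak2} is at most $o(1)+cs^{-1}\int|\bu|\,dxdt$, where the integral is over a boundary layer of width $2s$. It tends to zero with $s$ by the Hardy inequality.
\end{proof}

The quantity $\frac12\int\tr\sR$ is the kinetic energy needed to produce the stress $\sR$ by motion of the gas. Our aim is therefore to find subsolutions with $\mathcal G>0$ on $(0,T]$.

\section{Subsolution at the edge}\label{edge}

Let $D$ be non-convex. Fix any $d\in(0,1/2)$ such that $D$ and $K$ coincide in $\{r<3d\}$.

\begin{theorem}\label{edgethm}
There are constants $c_*,n_*>0$ and fields $(\varrho,\bu,\sR)$, independent of $x_3$ and $L$, which for every $L>0$ form a subsolution with data $(1,\bU(0))$ and
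\begin{equation}\label{reserve}
\mathcal G(t)\ge c_*Lt^{n_*},\qquad 0<t\le T .
\end{equation}
In $\Omega\cap\{r>2d\}$ we have $\varrho=1$ and $\dv\sR=0$, and $\bu$ is smooth there for $0\le t\le T$.
\end{theorem}

By Lemma \ref{lame}, the number $\delta=(1+\kappa)/2-\lambda$ lies in $(0,1/2)$. Set $N=3/(2\delta)>3$ and
\begin{equation}\label{param}
A=\varepsilon t^n,\qquad h=h_0(t/T)^N,\qquad Z=\frac{Ah^\kappa}{t},\qquad n_*=n+N\kappa-1 .
\end{equation}
Thus $Z$ is a constant multiple of $t^{n_*}$. The stress will have $L^1$ norm of order $Z$, and it will work against the shear at distance of order $h$ from the edge. We choose the parameters in this order: $n\ge17N$ large, $h_0\in(0,1/2)$ small, $\varepsilon$ small. In this section $c$ denotes positive constants independent of $h_0$ and $\varepsilon$, while $C$ may depend on $h_0$ but not on $\varepsilon$. Since $n\ge17N$,
\begin{equation}\label{quad}
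(\varepsilon t^{n-8N})^2\le C\varepsilon Z .
\end{equation}
The proof of Theorem \ref{edgethm} consists of four lemmas.

We begin with the motion in the cross-section. Let $\zeta(r)$ be a smooth cut-off equal to $1$ for $r\le d$ and to $0$ for $r\ge2d$. Define
\begin{equation}\label{mdef}
\bm=A\,\zeta(r)\big(1-\zeta(r/h^4)\big)\bV_h,\qquad
\varrho=1-\int_0^t\dv\bm\,ds,\qquad \bv=\bm/\varrho .
\end{equation}

\begin{lemma}\label{l41}
If $n$ is large and $\varepsilon$ is small, then $|\varrho-1|\le1/2$ and
\begin{gather}
\|\bm\|_{C^1(D)}+\|\bv\|_{C^1(D)}+\|\varrho-1\|_{C^1(D)}\le C\varepsilon t^{n-8N},\label{crude}\\
|p(\varrho)-1|\le\tfrac12A\omega_h .\label{press}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{lame1}, $|\nabla^j\bm|\le c_jAr^{1-j}\omega_h$ with $c_j$ independent of $n$. On $\spt\bm$ we have $r\ge dh^4$, so $\|\bm\|_{C^2}\le cAh^{-8}$. This gives $|\varrho-1|\le1/2$ for small $\varepsilon$, and \eqref{crude}. By the last inequality in \eqref{omega},
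\[
|\varrho-1|\le 2c_1\omega_{h(t)}\int_0^t\varepsilon s^n(t/s)^{N\kappa}ds\le\frac{2c_1T}{n+1-N\kappa}\,A\omega_h .
\]
Since $|p(\varrho)-1|\le2|\varrho-1|$, estimate \eqref{press} holds for large $n$.
\end{proof}

From now on $n$ is fixed.

\begin{lemma}\label{l42}
There is a smooth symmetric $2\times2$ tensor $\sR_\perp$ in $D\times(0,T]$ such that
\begin{gather}
\partial_t\bm+\dv\big(\bm\otimes\bv+p(\varrho)\Id-\St(\bv)+\sR_\perp\big)=0,\label{plane}\\
\tfrac12A\omega_h\Id\le\sR_\perp\le c\big(A\omega_h+Zr^{\kappa/2-1}\big)\Id,\qquad
\int_D\tr\sR_\perp\,dy\le cZ .\label{Rperp}
\end{gather}
\end{lemma}

\begin{proof}
The tensor $\St(\bV_h)-\omega_h\Id$ is divergence-free in $K$. Let $\Psi_h$ be its Airy function, normalized so that $\Psi_h$ and $\nabla\Psi_h$ vanish at a fixed point of $K$ with $r=d$. By \eqref{lame1} and \eqref{omega}, the $C^2$ norm of $\Psi_h$ on $K\cap\{d\le r\le2d\}$ is at most $ch^\kappa$. Put $\mathsf T=\cof\nabla^2(\zeta\Psi_h)$, extended by zero. It is divergence-free in $D$.

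The difference $\St(\bm)-A\mathsf T-A\omega_h\Id$ vanishes for $2dh^4\le r\le d$. For $r\ge d$ it is bounded by $cAh^\kappa$. For $r\le2dh^4$ it is bounded by $cAh^{-\kappa}r^{\kappa-1}\le cAh^\kappa r^{\kappa/2-1}$. Hence
\begin{equation}\label{e1}
|\St(\bm)-A\mathsf T-A\omega_h\Id|\le cZr^{\kappa/2-1}\quad\text{in }D .
\end{equation}

Let $\boldsymbol\phi$ be the logarithmic potential of $\partial_t\bm$, extended by zero outside $D$, so that $\Delta\boldsymbol\phi=\partial_t\bm$. Then $\mathsf G=\nabla\boldsymbol\phi+\nabla\boldsymbol\phi^\top-\dv\boldsymbol\phi\,\Id$ is smooth in $D\times(0,T]$ and $\dv\mathsf G=\partial_t\bm$. We have $|\partial_t\bm|\le ct^{-1}Ar\omega_h\le cZr^{-\kappa}$ and $\kappa<1$. Therefore
\begin{equation}\label{e2}
|\mathsf G(y)|\le cZ\int_{|y'|<2d}\frac{dy'}{|y'|^\kappa|y-y'|}\le cZ .
\end{equation}
By \eqref{crude} and \eqref{quad}, for small $\varepsilon$,
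\begin{equation}\label{e3}
|\St(\bv-\bm)|+|\bm\otimes\bv|\le C\varepsilon Z\le Z .
\end{equation}

Finally, $\mathsf H=\cof\nabla^2r^{1+\kappa/2}$ is divergence-free in $D$, and both its eigenvalues are positive constant multiples of $r^{\kappa/2-1}$. Set
\[
\sR_\perp=\St(\bv)-\bm\otimes\bv-(p(\varrho)-1)\Id-\mathsf G-A\mathsf T+c'Z\mathsf H .
\]
Then \eqref{plane} holds. For a large constant $c'$ the last term dominates the errors \eqref{e1}--\eqref{e3}, and \eqref{press} gives the pointwise bounds in \eqref{Rperp}. The integral bound follows from $\int_D\omega_h\,dy\le ch^\kappa$.
\end{proof}

Next we add a shear stress directed against $\nabla W$. Fix $\btau_0\in C_0^\infty(K;\mathbb R^2)$ with $\int_K\btau_0\cdot\nabla(r^\lambda\sin\lambda\theta)\,dy=-1$, and set
\begin{equation}\label{tau}
\btau=Bh^{-2}\btau_0(y/h),\qquad B=(AhZ)^{1/2}=Z\,t^{1/2}h^{(1-\kappa)/2}.
\end{equation}
For small $h_0$ the support of $\btau$ lies in $\{r<d\}$.

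\begin{lemma}\label{l43}
For a large constant $c''$ and small $h_0$, the $3\times3$ matrix
\[
\sR=\begin{pmatrix}\sR_\perp&\btau\\ \btau^\top& Z+c''hA^{-1}|\btau|^2\end{pmatrix}
\]
is positive definite, and
\begin{equation}\label{gain}
\int_D\tr\sR\,dy\le cZ,\qquad -\int_0^t\!\!\int_D\btau\cdot\nabla W\,dyds\ge c^{-1}h_0^{-\delta}Z .
\end{equation}
\end{lemma}

\begin{proof}
On $\spt\btau$ the radius $r$ is comparable to $h$, so $\sR_\perp\ge c^{-1}Ah^{-1}\Id$ there. Positivity follows by taking the Schur complement. The first inequality in \eqref{gain} follows from \eqref{Rperp} and $hA^{-1}\int|\btau|^2dy=cB^2/(Ah)=cZ$.

By Lemma \ref{corner} and the choice of $N$, for small $h_0$ we have
\[
\begin{split}
-\int_D\btau\cdot\nabla W\,dy&=Bh^{-1}\int_KW(hy,t)\dv\btau_0\,dy\ge c^{-1}Bh^{\lambda-1}\\
&=c^{-1}Zt^{1/2}h^{-\delta}=c^{-1}T^{3/2}h_0^{-\delta}Z/t .
\end{split}
\]
Since $\int_0^tZ(s)\,ds/s=Z(t)/n_*$, the second inequality follows.
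\end{proof}

It remains to define the axial velocity $w=W+\widetilde w$. Let $\widetilde w$ solve the linear parabolic problem
\begin{equation}\label{axial}
\begin{gathered}
\varrho\,\partial_t\widetilde w+\bm\cdot\nabla\widetilde w-\nu_1\Delta\widetilde w=(\varrho-1)(f-\partial_tW)-\bm\cdot\nabla W-\dv\btau,\\
\widetilde w|_{\partial D}=0,\qquad\widetilde w|_{t=0}=0 .
\end{gathered}
\end{equation}
By \eqref{crude} and \eqref{tau}, the $L^2(D)$ norm of the right side is at most $C\varepsilon t^{n-8N}$. The solution belongs to $W^{1,2}(0,T;L^2(D))\cap L^2(0,T;W^{1,2}_0(D))$ and is smooth in $D\times(0,T]$. Multiplying by $\widetilde w$ and using $\partial_t\varrho+\dv\bm=0$, we get
\begin{equation}\label{wt}
\|\widetilde w(t)\|_{L^2(D)}\le C\varepsilon t^{n-8N}.
\end{equation}
Equation \eqref{axial} is equivalent to
\begin{equation}\label{axial2}
\partial_t(\varrho w)+\dv(w\bm-\nu_1\nabla w+\btau)=\varrho f .
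\end{equation}
Put $\bu=(\bv,w)$. No field depends on $x_3$, so \eqref{mdef}, \eqref{plane} and \eqref{axial2} are exactly system \eqref{rel}. The continuity of $\sR$ in $L^1$ follows from \eqref{Rperp} by dominated convergence. Hence $(\varrho,\bu,\sR)$ is a subsolution with data $(1,\bU(0))$.

\begin{lemma}\label{l44}
This subsolution satisfies $\cL(t)\ge L\,(c^{-1}h_0^{-\delta}-C\varepsilon)\,Z$.
\end{lemma}

\begin{proof}
Multiplication of \eqref{axial2} by $w$ gives
\[
\frac d{dt}\int_D\tfrac12\varrho w^2dy+\nu_1\int_D|\nabla w|^2dy-\int_D\varrho fw\,dy=\int_D\btau\cdot\nabla w\,dy .
\]
The remaining terms of \eqref{loss} are integrals of $\frac12\varrho|\bv|^2$, $P(\varrho)$ and $\St(\bv):\nabla\bv$. They are quadratic in the quantities \eqref{crude}, so by \eqref{quad} they contribute at most $C\varepsilon Z$ per unit length. Likewise, \eqref{wt} gives $|\int_D\btau\cdot\nabla\widetilde w\,dy|=|\int_D\widetilde w\dv\btau\,dy|\le C\varepsilon Z$. Now apply \eqref{gain}.
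\end{proof}

\begin{proof}[Proof of Theorem \ref{edgethm}]
By Lemmas \ref{l43} and \ref{l44}, $\mathcal G\ge L(c^{-1}h_0^{-\delta}-c-C\varepsilon)Z$. Taking first $h_0$ and then $\varepsilon$ small, we obtain $\mathcal G\ge LZ$, which is \eqref{reserve}.

For $r>2d$ we have $\bm=\btau=0$ and $\varrho=1$, so $\dv\sR=0$ by \eqref{plane}. In that region $\widetilde w$ solves the heat equation with zero initial data, and is therefore smooth up to $t=0$.
\end{proof}

\section{Large disturbances}\label{large}

The reserve \eqref{reserve} is proportional to the length of the pipe. We now show that a localized disturbance costs an amount that does not depend on the length.

\begin{proposition}\label{distprop}
Under the hypotheses of Theorem \ref{thm1} there are $L_0,c_*,n_*>0$ such that for every $L\ge L_0$ some subsolution with data $(\varrho_0,\bu_0)$ satisfies $\mathcal G(t)\ge\frac12c_*Lt^{n_*}$ on $(0,T]$.
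\end{proposition}

\begin{proof}
Let $\mathcal K_0\subset D\times\mathbb R$ be a compact set containing the supports of $\varrho_0-1$ and $\bu_0-\bU(0)$. Choose $d$ so small that $r>3d$ on $\mathcal K_0$, and let $(\bar\varrho,\bar\bu,\bar\sR)$ be given by Theorem \ref{edgethm}. On a neighborhood $\mathcal V$ of $\mathcal K_0$, the pair $(\bar\varrho,\bar\bu)$ is a smooth solution of \eqref{ns1}, \eqref{ns2} for $0\le t\le T$. Fix an integer $J\ge n_*$. All constants below are independent of $L$.

Since $\varrho_0>0$, equations \eqref{ns1}, \eqref{ns2} determine recursively the formal time derivatives of density and momentum at $t=0$. These are local differential expressions in $(\varrho_0,\bu_0)$. In $\mathcal V$, let $\bm_j$ be the formal $j$th derivative of the momentum minus $\partial_t^j(\bar\varrho\bar\bu)|_{t=0}$. By locality, $\spt\bm_j\subset\mathcal K_0$. Take $\xi\in C_0^\infty(-1,1)$ equal to $1$ near $0$, and set
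\[
\bm^\flat=\xi(t/t_1)\sum_{j=0}^J\frac{t^j}{j!}\bm_j,\qquad
\varrho=\bar\varrho+\varrho_0-1-\int_0^t\dv\bm^\flat ds,\qquad
\varrho\bu=\bar\varrho\bar\bu+\bm^\flat .
\]
For small $t_1$ the density is bounded away from zero on $[0,T]$. The continuity equation holds exactly. Let $\mathbf r$ be the left side of \eqref{ns1} minus the right side, computed in $\mathcal V$ and extended by zero. It is smooth and supported in $\mathcal K_0$. The fields $\varrho$ and $\varrho\bu$ have the formal Taylor coefficients up to order $J$, so $\|\mathbf r(t)\|_{C^1}\le ct^J$ on $[0,T]$.

With $\partial_1^{-1}=\int_{-\infty}^{x_1}$, define a symmetric tensor by
\[
\mathsf G_{12}=\partial_1^{-1}r_2,\qquad \mathsf G_{13}=\partial_1^{-1}r_3,\qquad
\mathsf G_{11}=\partial_1^{-1}(r_1-\partial_2\mathsf G_{12}-\partial_3\mathsf G_{13}),
\]
and $\mathsf G_{22}=\mathsf G_{23}=\mathsf G_{33}=0$. Then $\dv\mathsf G=\mathbf r$ and $|\mathsf G|\le ct^J$ in $D\times\mathbb R$, and $\mathsf G$ vanishes for large $|x_3|$. For $0\le\eta\in C_0^\infty(\mathbb R)$, the tensor
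\[
\mathsf H=\eta(x_3)(\mathbf e_1\otimes\mathbf e_1+\mathbf e_2\otimes\mathbf e_2)+\eta(x_3-x_1)(\mathbf e_1+\mathbf e_3)\otimes(\mathbf e_1+\mathbf e_3)
\]
is nonnegative and divergence-free, and has bounded support in $D\times\mathbb R$. If $\eta=1$ on a long enough interval, then $\mathsf H$ is uniformly positive definite on $\spt\mathsf G$. So for large $c'$ and $L$ we obtain a subsolution in $\Omega$ by setting
\[
\sR=\bar\sR-\mathsf G+c't^J\mathsf H,\qquad \|\sR-\bar\sR\|_{L^1(\Omega)}\le ct^J .
\]

The pairs $(\varrho,\bu)$ and $(\bar\varrho,\bar\bu)$ are smooth in $\mathcal V$ and coincide outside $\mathcal K_0$. Subtracting their local energy identities and integrating over $\mathcal V\times(0,t)$, we find
\[
\cL(t)-\bar\cL(t)=-\int_0^t\!\!\int_{\mathcal V}\bu\cdot\mathbf r\,dxds .
\]
Therefore $\mathcal G\ge c_*Lt^{n_*}-ct^J\ge\frac12c_*Lt^{n_*}$ for large $L$.
\end{proof}

\section{Concentrated blobs}\label{blobs}

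In this section we convert the stress of a subsolution into kinetic energy of the gas. The shape of $D$ plays no role here.

\begin{theorem}\label{relthm}
Let $1\le\gamma\le1+1/4000$ and $q\in C[0,T]$. Suppose that some subsolution with data $(\varrho_0,\bu_0)$ satisfies $\mathcal G>q$ on $(0,T]$. Then there are $\varrho\in C([0,T];L^{4/3}(\Omega))$, bounded below by a positive constant, and $\bu\in L^2(0,T;W^{1,2}_0(\Omega))$, which satisfy \eqref{weak1}, \eqref{weak2} and $\cL=q$ a.e.\ in $(0,T)$.
\end{theorem}

The theorem follows by iterating the next statement.

\begin{proposition}\label{pert}
Let $(\varrho,\bu,\sR)$ be a subsolution, let $I\Subset(0,T)$ be an interval, and let $\chi\in C_0^\infty(I)$, $0\le\chi\le1$. Let $\sM,\mu_0$ be as in Lemma \ref{curve}, with $\sR-\sM$ positive definite in $\Omega\times\overline I$. Then for every $\varepsilon>0$ there are a subsolution $(\varrho',\bu',\sR')$, equal to $(\varrho,\bu,\sR)$ outside a compact subset of $\Omega\times I$, and a function $0\le e\in C_0^\infty(I)$, such that $\varrho'\ge\varrho-\varepsilon$ and, for all $t$,
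\begin{gather}
\|\varrho'-\varrho\|_{L^{4/3}}+\|\varrho'\bu'-\varrho\bu\|_{L^1}+\|\bu'-\bu\|_{W^{1,2}}\le\varepsilon,\label{p1}\\
|\cE'-\cE-e|\le\varepsilon,\qquad\|\varrho'\bu'\otimes\bu'-\varrho\bu\otimes\bu\|_{L^1}\le2e+\varepsilon,\label{p2}\\
e\le\tfrac12\mu_0\chi^2+\varepsilon,\qquad\int_Ie\,dt\ge\tfrac12\mu_0\int_I\chi^2dt-\varepsilon,\label{p3}\\
\|\sR'-\sR+\chi^2\sM\|_{L^1}\le\varepsilon .\label{p4}
\end{gather}
All norms are taken over $\Omega$.
\end{proposition}

In Step 1 we define the perturbation. Step 2 estimates the density and the velocity, and Step 3 estimates the stress. The iteration is carried out in Step 4.

\subsection{Step 1. The perturbation}

Let $\mathcal K$ be given by Lemma \ref{curve}, and let $\mathcal K'\subset\Omega$ be a compact neighborhood of $\mathcal K$. There is $\theta_0>0$ such that $\sR-\chi^2\sM\ge\theta_0\Id$ on $\mathcal K'\times\overline I$. Fix $\varepsilon_1<\theta_0/2$, small compared with $\varepsilon$, and take the corresponding $\Phi$ and $\beta$.

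The only remaining parameter is $\Lambda\to\infty$. Constants $c$ do not depend on $\Lambda$, and $o(1)$ is uniform in $t$. When $o(1)$ stands for a field, it is also uniform in $x$. Set
\begin{equation}\label{scales}
\sigma=10^{-3},\quad\mu=\mu_0\Lambda^{-2},\quad a_0=\Lambda^{-2-\sigma},\quad a_1=\Lambda^{-3/2},\quad\ell=\Lambda^{-7\sigma}.
\end{equation}
Note that $4(\gamma-1)\le\sigma$.

\paragraph{The blob.}
Put $\chi_0=\chi$. Choose $\chi_1,\dots,\chi_5\in C_0^\infty(I)$ with values in $[0,1]$ such that $\chi_{i+1}=1$ near $\spt\chi_i$. Define the center $X(t)$ and the radius $a(t)\in[a_0,\ell]$ of the blob by
\begin{gather*}
X=\Phi(\beta s(t)),\qquad\dot s=\Lambda\chi+\Lambda^{2/3}\chi_3,\qquad s(0)=0,\\
\log a=(1-\chi_4)\log\ell+(\chi_4-\chi_1)\log a_1+\chi_1\log a_0 .
\end{gather*}
So the blob first shrinks at rest to radius $a_1$ and starts to move. It then shrinks to radius $a_0$ and reaches full speed. Afterwards these stages are reversed. There are three regimes:
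\begin{equation}\label{regimes}
\begin{array}{llll}
\text{(i)}&t\in\spt\chi:&a=a_0,&|\dot X|^2+|\ddot X|\le c\Lambda^2;\\
\text{(ii)}&t\in\spt\chi_3\setminus\spt\chi:&a\le a_1,&|\dot X|^2+|\ddot X|\le c\Lambda^{4/3};\\
\text{(iii)}&t\notin\spt\chi_3:&&\dot X=\ddot X=0 .
\end{array}
\end{equation}
Moreover, $a\ge a_1$ outside $\spt\chi_1$ and $a=\ell$ outside $\spt\chi_4$. At all times $|\dot a|\le ca\log\Lambda$ and $|\ddot a|\le ca\log^2\Lambda$.

Let $g(z)=c\exp(-1/(1-|z|^2))$ for $|z|<1$ and $g=0$ elsewhere, with $\int g=1$. Then $|\nabla g|\le cg^{1-\sigma/20}$. Put $\Gamma(z)=\int_{|z|}^\infty\varsigma g(\varsigma)\,d\varsigma$. Write $g_a=a^{-3}g(\cdot/a)$ and $\Gamma_a=a^{-3}\Gamma(\cdot/a)$, so that $zg_a=-a^2\nabla\Gamma_a$. With $z=x-X(t)$ define
\[
\varrho_a=\mu g_a(z),\qquad\bv=\dot X+(\dot a/a)z,\qquad\varrho_\ell=\mu g_\ell(z).
\]
Here $\varrho_a$ is the density of the blob, and $\varrho_\ell$ is a shallow depression that supplies its mass. Both $(\varrho_a,\bv)$ and $(\varrho_\ell,\dot X)$ satisfy the continuity equation, and
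\begin{equation}\label{blobeq}
\begin{split}
\partial_t(\varrho_a\bv)+\dv(\varrho_a\bv\otimes\bv)&=\varrho_a\ddot X-\nabla(\mu a\ddot a\,\Gamma_a),\\
\partial_t(\varrho_\ell\dot X)+\dv(\varrho_\ell\dot X\otimes\dot X)&=\varrho_\ell\ddot X .
\end{split}
\end{equation}
The two densities are radial and have equal mass. Hence $\varrho_a-\varrho_\ell=\Delta\psi$, where $\psi$ is smooth, radial in $z$, supported in $|z|\le\ell$, and
\begin{equation}\label{psi}
|\nabla\psi|\le c\mu(|z|+a)^{-2}.
\end{equation}

\paragraph{The confining stress.}
Let $k(\varsigma)=(\varsigma^2+a_0^2)^{\sigma/2-1}$ and, with $\varsigma=|z|$,
\[
\mathsf H(z)=k\,\Id+\tfrac12\varsigma k'\Big(\Id-\frac{z\otimes z}{\varsigma^2}\Big).
\]
This tensor is smooth. Its radial eigenvalue is $k$ and its tangential eigenvalue is $k+\varsigma k'/2$. Consequently
\begin{equation}\label{halo}
\dv\mathsf H=0,\qquad\tfrac\sigma2k\,\Id\le\mathsf H\le k\,\Id .
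\end{equation}
Let $\eta(\varsigma)=\eta_0(\varsigma/\ell)$, where $\eta_0$ is a smooth nonincreasing cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\Pi(z)=-\int_{|z|}^\infty k\eta'\,d\varsigma$. Then
\begin{equation}\label{Pi}
\dv(\eta\mathsf H-\Pi\,\Id)=0,\qquad\spt\Pi\subset\{|z|\le2\ell\},\qquad|\nabla^j\Pi|\le c_j\ell^{-2-j}.
\end{equation}
We will use this tensor with the amplitude $F(t)=\Lambda^{6\sigma}\chi_2+\Lambda^{-1/4}\chi_5$.

\paragraph{The corrector.}
The tensors $\varrho_\ell\dot X\otimes\dot X$ and $F\Pi\,\Id$ will enter the new stress with a negative sign. We replace them by their time averages. For $\varphi\in\mathbb T^{10}$ set
\[
\mathsf O_0(\varphi,x)=\mu_0g_\ell(x-\Phi)\,\partial_\beta\Phi\otimes\partial_\beta\Phi,\qquad
\mathsf O_1(\varphi,x)=\Lambda^{6\sigma}\Pi(x-\Phi)\,\Id .
\]
Let $\widehat{\mathsf O}_i$ be given by \eqref{divisor}, with $x$ as a parameter. Define
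\[
\mathsf Y(x,t)=\dot s^{-2}\big(\chi^2\widehat{\mathsf O}_0+\chi_2\widehat{\mathsf O}_1\big)(\beta s(t),x)
\]
for $t\in\spt\chi_2$, and $\mathsf Y=0$ for other $t$.

\begin{lemma}\label{l61}
We have $\|\mathsf Y\|_{C^3(\Omega)}+\|\partial_t\mathsf Y\|_{C^3(\Omega)}=o(1)$ and
\begin{equation}\label{aver}
\big|\partial_t^2\mathsf Y-\varrho_\ell\dot X\otimes\dot X-F\Pi\,\Id+\chi^2\sM\big|\le\varepsilon_1+o(1).
\end{equation}
\end{lemma}

\begin{proof}
The $C^{35}$ norms of the $\mathsf O_i$ in $(\varphi,x)$ are at most $c\ell^{-38}=c\Lambda^{266\sigma}=o(\Lambda^{1/3})$. By \eqref{divisor}, $\widehat{\mathsf O}_i$ and $\partial_\beta\widehat{\mathsf O}_i$ are $o(\Lambda^{1/3})$ together with three derivatives in $x$.

On $\spt\chi_2$ we have $\dot s\ge\Lambda^{2/3}$ and $|\ddot s|+|\dddot s|\le c\Lambda$. So each of the coefficients $b=\chi^2\dot s^{-2}$ and $b=\chi_2\dot s^{-2}$ satisfies
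\[
|b\dot s|+|\dot b\dot s|+|b\ddot s|+|\ddot b|\le c\Lambda^{-1/3}.
\]
This proves the first assertion and shows that
\[
\partial_t^2\mathsf Y=\chi^2(\mathsf O_0-\langle\mathsf O_0\rangle)+\chi_2(\mathsf O_1-\langle\mathsf O_1\rangle)+o(1),
\]
where the $\mathsf O_i$ are evaluated at $\varphi=\beta s(t)$. On the other hand,
\[
\varrho_\ell\dot X\otimes\dot X+F\Pi\,\Id=\chi^2\mathsf O_0+\chi_2\mathsf O_1+O\big(\Lambda^{-1/3}\ell^{-3}+\Lambda^{-1/4}\ell^{-2}\big),
\]
and the remainder is $o(1)$. By \eqref{curve2}, $|\langle\mathsf O_0\rangle-g_\ell*\sM|\le\varepsilon_1$, while $g_\ell*\sM=\sM+o(1)$. Since $\langle\delta_\Phi\rangle$ has a bounded density,
\[
|\langle\mathsf O_1\rangle|\le c\Lambda^{6\sigma}\|\Pi\|_{L^1}\le c\Lambda^{6\sigma}\ell=o(1).
\]
Together these relations give \eqref{aver}.
\end{proof}

\paragraph{The new fields.}
Define the ambient gas $(\widetilde\varrho,\widetilde\bu)$ and the whole gas $(\varrho',\bu')$ by
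\begin{equation}\label{new}
\begin{aligned}
\widetilde\varrho&=\varrho-\varrho_\ell+\dv\dv\mathsf Y,&
\widetilde\varrho\,\widetilde\bu&=\varrho\bu-\varrho_\ell\dot X-\dv\partial_t\mathsf Y,\\
\varrho'&=\widetilde\varrho+\varrho_a,&
\varrho'\bu'&=\widetilde\varrho\,\widetilde\bu+\varrho_a\bv .
\end{aligned}
\end{equation}
By Lemma \ref{l61} and $\mu\Lambda\ell^{-4}\to0$,
\begin{equation}\label{ambient}
\|\widetilde\varrho-\varrho\|_{C^1(\Omega)}+\|\widetilde\bu-\bu\|_{C^1(\Omega)}=o(1).
\end{equation}
In particular, $\varrho'\ge\varrho-o(1)$. The pair $(\varrho',\bu')$ satisfies the continuity equation. Put
\begin{multline*}
\Sigma=\varrho_a\bv\otimes\bv-\varrho_\ell\dot X\otimes\dot X+\mu a\ddot a\,\Gamma_a\Id-\mathsf B(\ddot X-\bff,\psi\Id)\\
+F(\eta\mathsf H-\Pi\,\Id)+\partial_t^2\mathsf Y+\mathsf B(\bff,\mathsf Y).
\end{multline*}
By \eqref{B}, \eqref{blobeq} and \eqref{Pi}, $\partial_t(\varrho'\bu'-\varrho\bu)+\dv\Sigma=(\varrho'-\varrho)\bff$. Thus \eqref{rel} holds with
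\begin{equation}\label{Rnew}
\sR'=\sR+\Sigma-(\varrho'\bu'\otimes\bu'-\varrho\bu\otimes\bu)-(p(\varrho')-p(\varrho))\Id+\St(\bu'-\bu).
\end{equation}
For large $\Lambda$, the differences $\varrho'-\varrho$, $\bu'-\bu$ and $\sR'-\sR$ are smooth and supported in $\mathcal K'\times\spt\chi_5$.

\subsection{Step 2. Estimates of the density and velocity}

\begin{lemma}\label{l62}
The field $\bu'-\widetilde\bu$ is supported in $|z|\le a$ and satisfies
\[
\|\nabla(\bu'-\widetilde\bu)\|_{L^2}=o(1),\qquad a^2|\nabla(\bu'-\widetilde\bu)|\le c\Lambda^{-1/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{new}, $\bu'-\widetilde\bu=\phi\,(\bv-\widetilde\bu)$ with $\phi=\varrho_a/(\widetilde\varrho+\varrho_a)$. Put $\rho_*=\mu a^{-3}\le c\Lambda^{4+3\sigma}$ and $\Theta=\min\{\rho_*,\rho_*^{\sigma/20}\}$. We have
\[
\varrho_a\le c\rho_*,\qquad|\nabla\varrho_a|\le ca^{-1}\rho_*^{\sigma/20}\varrho_a^{1-\sigma/20},\qquad
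|\nabla\phi|\le c\,\frac{|\nabla\varrho_a|+\varrho_a}{(1+\varrho_a)^2}.
\]
Hence $\phi+a|\nabla\phi|\le c\Theta$, and
\[
|\nabla(\bu'-\widetilde\bu)|\le ca^{-1}\Theta\,(|\dot X|+\log\Lambda).
\]
It remains to bound the two numbers $a\Theta^2(|\dot X|+\log\Lambda)^2$ and $a\Theta(|\dot X|+\log\Lambda)$ in each regime of \eqref{regimes}.

In regimes (i) and (ii) we use $\Theta\le c\Lambda^{\sigma/4}$. In (i) the two numbers are at most $c\Lambda^{-\sigma/2}$ and $c\Lambda^{-1}$. In (ii) they are at most $c\Lambda^{-1/6+\sigma/2}$ and $c\Lambda^{-5/6+\sigma/4}$. In (iii) we use $\max\{\Theta,\Theta^2\}\le\rho_*^{1/3}=\mu^{1/3}/a$, so both are at most $c\Lambda^{-2/3}\log^2\Lambda$.
\end{proof}

\begin{lemma}\label{l63}
For large $\Lambda$, inequalities \eqref{p1}--\eqref{p3} hold with $e=\frac12\mu|\dot X|^2$.
\end{lemma}

\begin{proof}
We have $\|\varrho_a\|_{L^{4/3}}\le c\mu a_0^{-3/4}=o(1)$ and $\|\varrho_a\bv\|_{L^1}\le c\mu\Lambda=o(1)$. With \eqref{ambient} and Lemma \ref{l62} this gives \eqref{p1}. It also gives $\|P(\varrho')-P(\varrho)\|_{L^1}=o(1)$.

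Next, \eqref{new} implies the algebraic identity
\begin{equation}\label{mix}
\varrho'\bu'\otimes\bu'=\widetilde\varrho\,\widetilde\bu\otimes\widetilde\bu+\varrho_a\bv\otimes\bv-\mathsf N,\qquad
\mathsf N=\phi\widetilde\varrho\,(\bv-\widetilde\bu)\otimes(\bv-\widetilde\bu)\ge0 .
\end{equation}
Since $\phi\widetilde\varrho\le\min\{\varrho_a,\widetilde\varrho\}$, it follows from \eqref{regimes} that
\begin{equation}\label{N}
\|\mathsf N\|_{L^1}\le c\min\{\mu,a^3\}(|\dot X|+\log\Lambda)^2=o(1).
\end{equation}
Also $\int\varrho_a|\bv|^2dx=\mu|\dot X|^2+c\mu\dot a^2=2e+o(1)$. This proves \eqref{p2}.

Finally, $e=\frac12\mu_0\chi^2O(\beta s)+o(1)$ with $O=|\partial_\beta\Phi|^2$. By \eqref{divisor} and an integration by parts,
\[
\int_I\chi^2\big(O(\beta s)-\langle O\rangle\big)dt=-\int_I(\partial_\beta\widehat O)(\beta s)\,\frac d{dt}\Big(\frac{\chi^2}{\dot s}\Big)dt=o(1).
\]
So \eqref{p3} follows from \eqref{curve1}.
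\end{proof}

\subsection{Step 3. Estimates of the stress}

Insert \eqref{mix} into \eqref{Rnew} and use \eqref{ambient} and Lemma \ref{l61}. On $\mathcal K'\times I$ we obtain
\begin{equation}\label{Rsplit}
\sR'=\sR-\chi^2\sM+\mathsf N+F\eta\mathsf H+\mathsf E+\mathsf E_0,\qquad|\mathsf E_0|\le\varepsilon_1+o(1),
\end{equation}
where
\[
\mathsf E=\mu a\ddot a\,\Gamma_a\Id-\mathsf B(\ddot X-\bff,\psi\Id)-(p(\varrho')-p(\widetilde\varrho))\Id+\St(\bu'-\widetilde\bu).
\]
The tensor $\mathsf E$ is large and has no sign. The next lemma shows that the confining stress dominates it.

\begin{lemma}\label{l64}
For large $\Lambda$ we have $|\mathsf E|\le\frac\sigma2F\eta k+o(1)$.
\end{lemma}

\begin{proof}
The tensor $\mathsf E$ is supported in $|z|\le\ell$, where $\eta=1$. Its pressure term is supported in $|z|\le a$, and
\[
a^2|p(\varrho')-p(\widetilde\varrho)|\le ca^2(\varrho_a+\varrho_a^\gamma)\le c\big(\mu a^{-1}+\mu^\gamma a^{2-3\gamma}\big).
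\]
For $a\ge a_0$ the right side is at most $c\Lambda^{4(\gamma-1)+\sigma(3\gamma-2)}\le c\Lambda^{3\sigma}$. For $a\ge a_1$ it is at most $c\Lambda^{(5\gamma-6)/2}\le c\Lambda^{-1/3}$.

The first term of $\mathsf E$ is supported in $|z|\le a$ and is bounded by $c\mu a^{-1}\log^2\Lambda$. By \eqref{psi}, the second is bounded by $c\mu(|\ddot X|+1)(|z|+a)^{-2}$. Here $\mu|\ddot X|\le c$ on $\spt\chi$ and $\mu|\ddot X|\le c\Lambda^{-2/3}$ elsewhere. The last term is covered by Lemma \ref{l62}. Altogether,
\[
|\mathsf E|\le cF_*(|z|+a)^{-2},\qquad
F_*=\begin{cases}\Lambda^{3\sigma},&t\in\spt\chi_1,\\ \Lambda^{-1/3},&t\notin\spt\chi_1.\end{cases}
\]

Now $(|z|+a)^{-2}\le a_0^{-\sigma}k=\Lambda^{2\sigma+\sigma^2}k$. We have $F\ge\Lambda^{6\sigma}$ on $\spt\chi_1$ and $F\ge\Lambda^{-1/4}$ on $\spt\chi_4$. Hence $F_*\Lambda^{2\sigma+\sigma^2}=o(F)$ on $\spt\chi_4$, which proves the claim at these times. Outside $\spt\chi_4$ we have $a=\ell$, so $|\mathsf E|\le c\Lambda^{-1/3}\ell^{-2}=o(1)$.
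\end{proof}

\begin{proof}[Proof of Proposition \ref{pert}]
By \eqref{Rsplit}, \eqref{halo} and Lemma \ref{l64},
\[
\sR'\ge(\theta_0-\varepsilon_1-o(1))\,\Id\quad\text{on }\mathcal K'\times I .
\]
Elsewhere $\sR'=\sR$. So $(\varrho',\bu',\sR')$ is a subsolution for large $\Lambda$. Since $F\int\eta k\,dx\le c\Lambda^{6\sigma}\ell=o(1)$, the same relations and \eqref{N} give \eqref{p4}. The other assertions are contained in \eqref{ambient} and Lemma \ref{l63}.
\end{proof}

\subsection{Step 4. Proof of Theorem \ref{relthm}}

For a subsolution put $\cD=\cL-q\in C[0,T]$. Call the subsolution admissible if $\mathcal G>q$, that is,
\begin{equation}\label{adm}
\tfrac12\int_\Omega\tr\sR\,dx<\cD(t),\qquad0<t\le T .
\end{equation}

\begin{lemma}\label{l65}
For every admissible subsolution and every $\varepsilon>0$ there is an admissible subsolution with the same data such that $\varrho'\ge\varrho-\varepsilon$, inequality \eqref{p1} holds for all $t$, and
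\[
\int_0^T\cD'dt\le\frac12\int_0^T\cD\,dt,\qquad
\|\varrho'\bu'\otimes\bu'-\varrho\bu\otimes\bu\|_{L^1(Q_T)}\le3\int_0^T\cD\,dt .
\]
\end{lemma}

\begin{proof}
Adding to $\sR$ a positive smooth function of $t$ times $\Id$ does not affect \eqref{rel}. So we may assume that $\frac34\cD<\frac12\int\tr\sR\,dx<\cD$ on $(0,T]$.

Choose an interval $[t',t'']\subset(0,T)$ that carries more than $9/10$ of $\int_0^T\cD\,dt$. The set $\sR([t',t''])$ is compact in $L^1(\Omega)$. Hence there is $\xi\in C_0^\infty(\Omega)$, $0\le\xi<1$, with $\frac12\int\xi\tr\sR\,dx>\frac23\cD$ on $[t',t'']$. Divide $[t',t'']$ into finitely many intervals $I_j$, pick $t_j\in I_j$, and set $\sM_j=\xi\sR(\cdot,t_j)$ and $\mu_j=\int\tr\sM_j\,dx$. If the intervals are short, then
\[
\sR-\sM_j>0\ \text{ in }\Omega\times\overline I_j,\qquad\tfrac23\cD<\tfrac12\mu_j<\cD\ \text{ on }\overline I_j .
\]
Take cut-offs $\chi^{(j)}$, supported in the interior of $I_j$, with $\sum_j\int(\chi^{(j)})^2\cD\,dt\ge\frac9{10}\int_0^T\cD\,dt$. Apply Proposition \ref{pert} on each $I_j$ with a small parameter $\varepsilon'\le\varepsilon$. Let $e$ be the sum of the resulting functions, and let $e_*=\frac12\sum_j\mu_j(\chi^{(j)})^2$.

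Nothing changes for $t\le t'$. On $[t',T]$, inequalities \eqref{p1}--\eqref{p4} give
\[
\cD'=\cD-e+O(\varepsilon'),\quad e\le e_*+\varepsilon',\quad
\tfrac12\int\tr\sR'dx=\tfrac12\int\tr\sR\,dx-e_*+O(\varepsilon').
\]
Inequality \eqref{adm} holds with a uniform margin on $[t',T]$, so it persists for small $\varepsilon'$. By \eqref{p3}, $\int e\,dt=\int e_*dt+O(\varepsilon')$, and $\frac35\int\cD\,dt\le\int e_*dt\le\int\cD\,dt$. Together with \eqref{p2} this yields the two remaining inequalities.
\end{proof}

We apply Lemma \ref{l65} repeatedly, with parameters $\varepsilon$ whose sum is less than half the infimum of the density of the first subsolution. This gives admissible subsolutions $(\varrho_i,\bu_i,\sR_i)$ with $\int_0^T\cD_i\,dt\le c2^{-i}$. By \eqref{adm}, $\sR_i\to0$ in $L^1(Q_T)$. By \eqref{p1},
\[
\varrho_i\to\varrho\ \text{ in }C([0,T];L^{4/3}(\Omega)),\qquad
\bu_i\to\bu\ \text{ in }L^2(0,T;W^{1,2}_0(\Omega)),
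\]
and $\varrho$ is bounded below by a positive constant. The sequences $\varrho_i\bu_i$ and $\varrho_i\bu_i\otimes\bu_i$ are Cauchy in $L^1(Q_T)$. Convergence a.e.\ along a subsequence identifies their limits as $\varrho\bu$ and $\varrho\bu\otimes\bu$. Since $\gamma<4/3$, the functions $p(\varrho_i)$ and $P(\varrho_i)$ converge in $L^1(Q_T)$ as well.

Passing to the limit in the identities of Lemma \ref{subweak}, we obtain \eqref{weak1} and \eqref{weak2}. Finally, $\cL_i\to\cL$ and $\cL_i-q=\cD_i\to0$ in $L^1(0,T)$. Hence $\cL=q$ a.e. \qed

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{final}

\subsection{Proof of Theorem \ref{thm1}}

Take $L_0,c_*,n_*$ from Proposition \ref{distprop} and set $c_0=c_*L_0/4$. For $L\ge L_0$ and $\vartheta\in[0,c_0]$, the subsolution of that proposition satisfies $\mathcal G>q$ on $(0,T]$ with $q(t)=\vartheta t^{n_*}$. Theorem \ref{relthm} gives a pair satisfying \eqref{weak1}, \eqref{weak2} and \eqref{concl}. The function $q$ is nonnegative and nondecreasing, and the identity $\cL=q$ shows that $\cE\in L^\infty(0,T)$. So this pair is a finite energy weak solution. \qed

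\subsection{Proof of Theorem \ref{thm2}}

If $D$ is not convex, we repeat the preceding argument with the subsolution of Theorem \ref{edgethm} and $c_0=c_*L/2$. No restriction on $L$ arises.

Let $D$ be convex. We use the relative energy method, as in \cite{FJN}. The function $\Delta W_0$ is bounded. Comparison with quadratic barriers in strips containing $D$ gives $0\le W_0\le c\operatorname{dist}(y,\partial D)$. By the interior gradient estimate, $\nabla W_0$ is bounded. Hence $W_0$ is a uniform limit of functions in $C_0^\infty(D)$ whose gradients are uniformly bounded and converge a.e. So we may test \eqref{weak1} with $\bU$ and the continuity equation with $\frac12|\bU|^2$.

Let $(\varrho,\bu)$ be a finite energy weak solution. Put
\[
\mathbf z=\bu-\bU,\qquad\mathcal H(t)=\int_\Omega\big(\tfrac12\varrho|\mathbf z|^2+P(\varrho)\big)dx .
\]
We combine the two identities just mentioned with $\cL\ge0$. Using $\dv\bU=0$, $\bU\cdot\nabla\bU=0$ and $\dv\St(\bU)=\partial_t\bU-\bff$, we obtain for a.e.\ $t$
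\begin{multline*}
\mathcal H(t)+\nu_1\int_0^t\!\!\int_\Omega|\nabla\mathbf z|^2dxds\\
\le\int_0^t\!\!\int_\Omega\Big((\varrho-1)(\bff-\partial_t\bU)\cdot\mathbf z-\varrho\,(\mathbf z\cdot\nabla\bU)\cdot\mathbf z\Big)dxds .
\end{multline*}
The last term is bounded by $c\int_0^t\mathcal H\,ds$. Treating the cases $\varrho\le2$ and $\varrho>2$ separately, we have
\[
|\varrho-1||\mathbf z|\le\varepsilon|\mathbf z|^2+c(\varepsilon)\big(P(\varrho)+\varrho|\mathbf z|^2\big)
\]
for every $\varepsilon>0$. The field $\bff-\partial_t\bU$ is bounded, so the Poincar\'e inequality gives
\[
\mathcal H(t)+\frac{\nu_1}2\int_0^t\!\!\int_\Omega|\nabla\mathbf z|^2dxds\le c\int_0^t\mathcal H\,ds .
\]
By the Gronwall lemma, $\varrho=1$ and $\bu=\bU$. \qed

\appendix
\section{Proof of Lemmas \ref{lame}, \ref{corner} and \ref{curve}}\label{app}

\paragraph{Proof of Lemma \ref{lame}.}
We use two classical facts about the Dirichlet problem for $\dv\St$ in $K$.

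First, the homogeneous problem has a nontrivial solution $r^s\mathbf g(\theta)$, $s\in\mathbb C$, exactly when $s$ is a nonzero root of
\begin{equation}\label{pencil}
(3\nu_1+\nu_2)^2\sin^2(s\alpha)=(\nu_1+\nu_2)^2s^2\sin^2\alpha ,
\end{equation}
see \cite[\S3.1]{KMR2}. For $\nu_1+\nu_2=0$ the operator is $\nu_1\Delta$, and this is elementary.

Second, suppose that the strip $|\operatorname{Re}s|\le\kappa'$ contains no such exponent. Let $\mathbf F\in C^\infty(\overline K)$ be supported in $1/2\le r\le2$. Then the Dirichlet problem for $\dv\St(\bV)=\mathbf F$ has a solution, smooth in $\overline K\setminus\{0\}$, with
\begin{equation}\label{kond}
|\nabla^j\bV|\le c_j\|\mathbf F\|_{C^j}\,r^{-j}\min\{r,1/r\}^{\kappa'},\qquad j\ge0 .
\end{equation}
Indeed, by Kondratiev's theorem the problem is uniquely solvable in the weighted Sobolev spaces associated with each of the lines $\operatorname{Re}s=\pm\kappa'$. The two solutions coincide because no exponent lies between the lines, see \cite{Kon} and \cite[\S6.1]{KMR1}. The Sobolev embedding on dyadic sectors gives \eqref{kond}.

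For $s_0=2\lambda-1$ we have $s_0\alpha=2\pi-\alpha$, so $\sin(s_0\alpha)=|\sin\alpha|>s_0|\sin\alpha|$. Choose $s_0<\kappa<\kappa'<\lambda$ with $\sin(\kappa'\alpha)>\kappa'|\sin\alpha|$. By concavity of the sine on $[0,\pi]$, we get $\sin(s_1\alpha)>s_1|\sin\alpha|$ for $0<s_1\le\kappa'$. Hence, for $s=s_1+is_2\ne0$ with $|s_1|\le\kappa'$,
\[
|\sin(s\alpha)|^2=\sin^2(s_1\alpha)+\sinh^2(s_2\alpha)>|s|^2\sin^2\alpha .
\]
Since $3\nu_1+\nu_2>\nu_1+\nu_2\ge0$, equation \eqref{pencil} has no nonzero root in the strip.

By a dyadic partition of unity, write $\nabla\omega_1=\sum_{i\in\mathbb Z}\mathbf F_i$, where $\mathbf F_i$ is supported in $2^{i-1}\le r\le2^{i+1}$ and $|\nabla^j\mathbf F_i|\le c_j2^{-(2+j)i-\kappa|i|}$. Rescaling \eqref{kond}, we obtain solutions $\bV^{(i)}$ with
\[
|\nabla^j\bV^{(i)}|\le c_jr^{-j}\,2^{-\kappa|i|-\kappa'|i-\log_2r|}.
\]
Since $\kappa<\kappa'$, their sum $\bV$ satisfies $|\nabla^j\bV|\le c_jr^{-j}\min\{r,1/r\}^\kappa$. This is \eqref{lame1} for $h=1$. The general case follows from $\omega_h(y)=h^{-1}\omega_1(y/h)$. \qed

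\paragraph{Proof of Lemma \ref{corner}.}
We have $W_0\in W^{1,2}_0(D)$ and $\Delta W_0\in L^2(D)$. By \cite[Ch.~4]{Gr}, there is a constant $c_W$ such that $W_0-c_Wr^\lambda\sin\lambda\theta$ belongs to $W^{2,2}$ near the vertex. This difference vanishes at $0$ and is H\"older continuous with every exponent less than $1$. It is therefore $o(r^\lambda)$.

The function $W_0$ is positive and superharmonic. By the Hopf lemma, $W_0\ge c\,r^\lambda\sin\lambda\theta$ on a small arc $r=\text{const}$, with $c>0$. The maximum principle extends this inequality to the enclosed sector. Hence $c_W>0$. \qed

\paragraph{Proof of Lemma \ref{curve}.}
Choose a connected open set $\Omega'\Subset\Omega$ containing $\spt\sM$, and a compact neighborhood $\mathcal K\subset\Omega$ of $\overline{\Omega'}$.

For small $\epsilon>0$ define $\mathbf j:\mathbb T^9\to\mathbb R^3$ by $j_i=\epsilon\sum_{l=1}^3\sin2\pi\varphi_{il}$. The characteristic function of each component is the cube of the Bessel function $J_0$, up to scaling, and so is integrable. The components are independent. Hence the distribution of $\mathbf j$ has a continuous density $\mathcal J$, supported in a ball of radius $6\epsilon$. Fix $\epsilon$ so small that $\Omega'+\spt\mathcal J\subset\mathcal K$ and $|\mathcal J*\sM-\sM|\le\varepsilon_1/3$.

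The measure $\mu_0^{-1}\sM\,dx$ is a weak limit of finite sums $\sum c_i\,\mathbf n_i\otimes\mathbf n_i\,\delta_{x_i}$ with $x_i\in\Omega'$, $|\mathbf n_i|=1$, $c_i>0$ and $\sum c_i=1$. Each such sum is in turn a weak limit of measures
\[
\mathsf m_Y=\frac1S\int_0^SY'\otimes Y'\,\delta_{Y(s)}\,ds ,
\]
where $Y$ is a smooth $S$-periodic curve in $\Omega'$ with $|Y'|\le1$. To see this, let $Y$ follow a fixed closed tour through the points $x_i$. At each $x_i$, let it spend the time $c_iS'$ running back and forth along a short segment parallel to $\mathbf n_i$, at unit speed except for a small fraction of that time. Then let $S'\to\infty$, while the length of the segments and the exceptional fraction tend to zero.

Convolution with $\mathcal J$ turns weak convergence into uniform convergence. So we can fix $Y$ with
\[
|\mu_0\,\mathcal J*\mathsf m_Y-\sM|\le2\varepsilon_1/3,\qquad\frac1S\int_0^S|Y'|^2ds\ge1-\varepsilon_1/2 .
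\]
Put $\Phi(\varphi_0,\varphi')=Y(S\varphi_0)+\mathbf j(\varphi')$. The density of $\langle\delta_\Phi\rangle$ is at most $\max\mathcal J$. For $\beta_0=(1/S,0,\dots,0)$ we have $\partial_{\beta_0}\Phi=Y'$ and $\langle\partial_{\beta_0}\Phi\otimes\partial_{\beta_0}\Phi\,\delta_\Phi\rangle=\mathcal J*\mathsf m_Y$. Replacing $\beta_0$ by a nearby $\beta$ changes $\partial_\beta\Phi$ and this density by $O(|\beta-\beta_0|)$ in $L^\infty$. Any Diophantine $\beta$ close enough to $\beta_0$ therefore satisfies \eqref{curve1} and \eqref{curve2}. \qed

\end{document}
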